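\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thr}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\upharpoonright}
\DeclareMathOperator{\rk}{rk}

\title[Lindel\"of Spaces that are Not Dually Discrete]{Lindel\"of Spaces that are Not Dually Discrete, and Function Spaces and Box Products that are Not $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ assign an open neighborhood to each point of a space $X$. A kernel of $U$ is a set $S$ with $\bigcup\{U(x):x\in S\}=X$. If every such $U$ has a discrete kernel then $X$ is dually discrete, and if the kernel can also be taken closed then $X$ is $D$.

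We give a consistent negative answer to the question whether Lindel\"of spaces are dually discrete, and we find non-$D$ spaces in two classes where the known theorems point the other way:

(1) under (CH) there is a zero-dimensional $X$ which is not dually discrete, although $X^\om$ is hereditarily Lindel\"of and hereditarily separable;

(2) in ZFC there is a space $Z$ such that $C_p(Z)^\om$ is Lindel\"of but $C_p(Z)$ is not $D$, and there is a Lindel\"of topological group which is not $D$; and

(3) if $\kappa^{<\kappa}=\kappa$ for some uncountable $\kappa$, then there is a space whose countable box and nabla powers are paracompact but not $D$.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the kernels of neighborhood assignments in spaces with strong covering properties. A \emph{neighbornet} on a space $X$ is a function $U$ which chooses an open neighborhood $U(x)$ of each point $x$. For $S\sub X$ put $U(S)=\bigcup_{x\in S}U(x)$, and call $S$ a \emph{kernel} of $U$ if $U(S)=X$. The space is \emph{$D$} if each neighbornet has a closed discrete kernel \cite{vDP}. It is \emph{dually discrete} if each neighbornet has a discrete kernel \cite{vMTW}.

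Every neighbornet has a scattered kernel: just keep choosing points which are not yet covered. In a compact space it has a finite kernel. Van Douwen's problem asks whether, in between, regular Lindel\"of spaces are $D$. Aurichi \cite{Aur} proved that Menger spaces are. Soukup and Szeptycki \cite{SS} obtained a Hausdorff counter-example from $\diamondsuit$. Recently Tsaban \cite{Tsa} constructed a regular, hereditarily Lindel\"of one from the Continuum Hypothesis, (CH). He also announced that $\mathfrak d=\om_1$ suffices, and that under (CH) the countable power can be made hereditarily Lindel\"of.

This leaves the weak form of the problem: \emph{is every Lindel\"of, or at least every hereditarily Lindel\"of, space dually discrete?} (See \cite{AJW,BTW,GruS,vMTW} for the question and its background.) Dropping `closed' makes a large difference. For instance, $\om_1$ is dually discrete \cite{BTW}, but it is not $D$.

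Our main result, Theorem~\ref{th:main} in Section~\ref{sec:dd}, is that under (CH) the answer is no. The example has a countable power which is both hereditarily Lindel\"of and hereditarily separable, and it carries a neighbornet for which not even a finite union of discrete sets is a kernel. Since Lindel\"of spaces are paracompact, it follows that paracompact spaces are not provably dually discrete either.

As in \cite{SS,Tsa}, each new point in the construction has to escape a listed potential kernel, while remaining covered by certain countable families of open sets. In those papers the two tasks are compatible because the families are indexed by sets which accumulate somewhere, and a closed discrete set cannot contain them. That is no protection against a discrete set. We use families of infinite scattered height instead. To have enough of them we build in hereditary separability at the same time, by the HFD method of Hajnal and Juh\'asz (see \cite{Juh}). We do not know whether there is an example in ZFC.

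For the $D$-property itself we do get ZFC examples, and with a great deal of structure. Buzyakova \cite{Buz} showed that $C_p(Z)$, the continuous real-valued functions on $Z$ with the pointwise topology, is hereditarily $D$ when $Z$ is compact. Gruenhage \cite{GruN} extended this to Lindel\"of $\Sigma$-spaces $Z$. So one might hope that van Douwen's problem has a positive answer for function spaces. In Section~\ref{sec:cp} we show that it does not, even if $Z$ has just one non-isolated point and $C_p(Z)^\om$ is Lindel\"of. Nor does it have a positive answer for topological groups.

Box products are the other class we consider. The \emph{box power} $\square X^\om$ is $X^\om$ with all products of open sets as a base. The \emph{nabla power} $\nabla X^\om$ is its quotient under equality mod finite; Kunen \cite{Kun} made it the main tool for proving box products paracompact. Barriga-Acosta and Gartside \cite{BG} asked which of these spaces are $D$, with the paracompact ones especially in mind, and they proved that most of those known to be paracompact are $D$. They also gave examples which are not $D$, but no paracompact one. In Section~\ref{sec:box} we find an $X$ for which both powers are paracompact and neither is $D$. This needs an uncountable $\kappa$ with $\kappa^{<\kappa}=\kappa$, an assumption which can only fail at the price of large cardinals. Our $X$ is not compact.

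Section~\ref{sec:pre} contains the tools. These are a lemma on scattered height, which is used in Section~\ref{sec:dd}, and a machine for making non-$D$ groups, which is used only in Sections~\ref{sec:cp} and~\ref{sec:box}.

\section{Preliminaries}\label{sec:pre}

From now on all spaces are Tychonoff. We write $L(X)$ for the Lindel\"of number of $X$. Unless we say otherwise, elementary submodels are submodels of $H(\theta)$ for a large enough regular $\theta$.

Closed subspaces inherit both the $D$-property and dual discreteness. Indeed, let $U$ be a neighbornet on a closed subspace $Y$ of $X$. Extend each $U(y)$ to an open subset of $X$ with the same trace on $Y$, and assign $X\setminus Y$ to the remaining points. If $S$ is a kernel of the result, then $S\cap Y$ is a kernel of $U$.

\subsection{Tall Sets}

For a space $A$, let $A^{(0)}=A$ and let $A^{(j+1)}$ be the set of non-isolated points of $A^{(j)}$. Call $A$ \emph{tall} if $A^{(j)}\ne\emptyset$ for every $j<\om$. In that case every $A^{(j)}$ is infinite.

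\begin{lemma}\label{l:tall}
\textup{(1)} A space is tall if and only if it is not a finite union of discrete subsets. So a tall space stays tall when finitely many discrete subsets are removed.

\textup{(2)} An uncountable, hereditarily separable space has a countable tall subset.

\textup{(3)} Let $A$ be tall, let $\mathcal B$ be a base for $A$, and let $B\sub A$. Suppose that $B\cap O\cap A^{(j)}$ is infinite whenever $O\in\mathcal B$, $j<\om$ and $O\cap A^{(j)}$ is infinite. Then $B$ is tall.
\end{lemma}
\begin{proof}
(1) If $A^{(n)}=\emptyset$ then $A$ is the union of the discrete sets $A^{(j)}\setminus A^{(j+1)}$, for $j<n$. For the converse we show, by induction on $n$, that if $A$ is a union of $n$ discrete sets then $A^{(n)}=\emptyset$. This is trivial for $n=0$. Let $n>0$ and $a\in A$. Take one of the discrete sets containing $a$, and an open $O$ which meets it only in $a$. The open set $O\setminus\{a\}$ is a union of $n-1$ discrete sets, so by induction it misses $A^{(n-1)}$. Hence $a\notin A^{(n)}$.

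(2) Let $Y$ be the space. Recursively take $C_j$ countable and dense in $Y\setminus\bigcup_{i<j}C_i$, and let $C=\bigcup_j C_j$. The $C_j$ are non-empty, and each point of $C_{j+1}$ is an accumulation point of $C_j$. By induction, $C^{(j)}\supseteq\bigcup_{i\ge j}C_i$.

(3) We check by induction that $B\cap A^{(j)}\sub B^{(j)}$. Let $b\in B\cap A^{(j+1)}$. Each basic neighborhood of $b$ has infinite intersection with $A^{(j)}$, hence with $B\cap A^{(j)}$, which is contained in $B^{(j)}$. So $b\in B^{(j+1)}$. Finally, $B\cap A^{(j)}$ is non-empty: apply the hypothesis to a basic neighborhood of a point of $A^{(j+1)}$.
\end{proof}

\subsection{A Machine to Make Groups that are Not \texorpdfstring{$D$}{D}}\label{ssec:machine}

Fix an infinite cardinal $\kappa$ with $\kappa^{<\kappa}=\kappa$, and note that $\kappa$ is regular. The main case is $\kappa=\om$. A set is \emph{small} if it has size less than $\kappa$.

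Let $H=H(\kappa^+)$, and let $\rk(y)=\sup\{\rk(x)+1:x\in y\}$ be the usual rank. For $y\in H$ and small $F\sub H$ put
\[[y,F]=\{z\in H: z\cap F=y\cap F\}.\]
These sets form a clopen base for a Hausdorff topology on $H$, in which small intersections of open sets are open.

We want a subspace $G$ of $H$ whose closed discrete subsets are themselves \emph{points} of $G$. As it stands this is circular, since adding points changes which sets are closed. Rank breaks the circle.

\begin{de}
Define $G=G_\kappa\sub H$ by recursion on rank. A set $a\in H$ is \emph{thin} if $a\sub G$ and no point of $G$ of rank less than $\rk(a)$ is an accumulation point of $a$. A set belongs to $G$ if it is the union of a small family of thin sets.
\end{de}

Whether $a$ is thin depends only on the members of $G$ of rank less than $\rk(a)$, so the recursion is legitimate. Subsets of thin sets are thin. Therefore:
\begin{enumerate}
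\item[(G1)] every member of $G$ is a subset of $G$ of size at most $\kappa$, and $G$ is closed under subsets and small unions;
\item[(G2)] every closed discrete subset of $G$ of size at most $\kappa$ is thin, and so belongs to $G$.
\end{enumerate}
By (G1), $G$ is a Boolean group under symmetric difference. It is a topological group, because the basic open sets are the cosets of the subgroups $G\cap[\emptyset,F]$.

\begin{thr}\label{th:machine}
Give $G^\om$ the product topology if $\kappa=\om$, and the box topology if $\kappa>\om$. Then $L(G^\om)\le\kappa$, but $G$ is not $D$.
\end{thr}

The proof cuts points down to an elementary submodel. Such truncations are a classical way to prove that subspaces of $\Sigma$-products are Lindel\"of, going back to Pol \cite{Pol}. They are also used in \cite{Tsa}, and the neighbornet below is the analogue of the one there. Here the recursion on rank takes the place of an enumeration of length $\om_1$.

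Call an elementary submodel $M$ \emph{suitable} if $|M|=\kappa$, $\kappa+1\sub M$, $G\in M$, and $M$ is closed under sequences of length less than $\kappa$. Any $\kappa$ many elements of $H(\theta)$ lie in a suitable model. For suitable $M$, the set $\delta_M=M\cap\kappa^+$ is an ordinal. Members of $M$ of size at most $\kappa$ are subsets of $M$, and members of $M\cap H$ have rank less than $\delta_M$.

\begin{lemma}\label{l:avoid}
Let $M$ be suitable, let $a$ be thin with $\rk(a)\ne\delta_M$, and let $x\in G\setminus M$. Then there is an $N\in M$ such that $x\in N$ and $N\cap M\cap a=\emptyset$.
\end{lemma}
\begin{proof}
If $\rk(a)<\delta_M$ and $\rk(a)\le\rk(x)$, take $N=\{z\in G:\rk(z)\ge\rk(a)\}$.

Otherwise let $p=x\cap M$. Then $p\in G$ and $\rk(p)\le\min(\rk(x),\delta_M)<\rk(a)$. As $a$ is thin, there is a small $F$ with $[p,F]\cap a\sub\{p\}$. Put $F_0=F\cap M$. Both $F_0$ and $x\cap F_0$ are small subsets of $M$, so they belong to $M$. Let $N$ be $\{z\in G:z\cap F_0=x\cap F_0\}$, with the point $p$ removed if $p\in M$. Then $N\in M$ and $x\in N$.

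Take $z\in N\cap M$. Then $z\ne p$. Also $z\sub M$, so $z\cap F=z\cap F_0=x\cap F_0=p\cap F$. Hence $z\notin a$.
\end{proof}

\begin{prop}\label{pr:robust}
Let $\mathcal A$ be a family of small subsets of $G$. Suppose every subset of $G$ of size at most $\kappa$ is disjoint from some member of $\mathcal A$. Then there is an $\mathcal A'\sub\mathcal A$ of size at most $\kappa$ such that every $y\in G$ is disjoint from some member of $\mathcal A'$.
\end{prop}
\begin{proof}
Choose suitable models $M_j$, for $j<\kappa$, such that $\mathcal A\in M_j$ and the ordinals $\delta_{M_j}$ are distinct. Let $\mathcal A'=\mathcal A\cap\bigcup_j M_j$.

Take $y\in G$, and write $y=\bigcup_{i<\mu}a_i$, where $0<\mu<\kappa$ and each $a_i$ is thin. Some $M=M_j$ has $\delta_M\ne\rk(a_i)$ for all $i<\mu$. By hypothesis there is an $A\in\mathcal A$ disjoint from $M$. For $x\in A$ and $i<\mu$, let $N_{x,i}$ be given by Lemma~\ref{l:avoid} for $x$ and $a_i$, and put $N=\bigcup_{x\in A}\bigcap_{i<\mu}N_{x,i}$. Then $N\in M$, $A\sub N$ and $N\cap M\cap y=\emptyset$.

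By elementarity there is an $A'\in\mathcal A\cap M$ with $A'\sub N$. Being small, $A'$ is a subset of $M$. So $A'\cap y=\emptyset$.
\end{proof}

It is convenient to record how this will be applied.

\begin{cor}\label{c:robust}
Let $M$ be suitable, and let $\mathcal A\in M$ be a family of small subsets of $G$, one of which is disjoint from $M$. Then every $y\in G$ is disjoint from some member of $\mathcal A\cap M$.
\end{cor}
\begin{proof}
If some set of size at most $\kappa$ met every member of $\mathcal A$, there would be such a set in $M$. It would be a subset of $M$, contrary to hypothesis. So Proposition~\ref{pr:robust} applies. By elementarity we can take $\mathcal A'\in M$, and then $\mathcal A'\sub M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:machine}]
Let $\mathcal U$ be an open cover of $G^\om$, and let $M$ be suitable with $\mathcal U\in M$. We show that $\mathcal U\cap M$ covers. Take $y=(y_n)_n$ in $G^\om$.

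By (G1), $(y_n\cap M)_n$ is a point of $G^\om$. So there are small sets $I\sub\om$ and $F\sub G$ such that
\[\{z\in G^\om: z_n\cap F=y_n\cap M\cap F\text{ for all }n\in I\}\]
is contained in a member of $\mathcal U$. Put $F_0=F\cap M$, and for small $A\sub G$ let
\[O(A)=\{z\in G^\om: z_n\cap F_0=y_n\cap F_0\text{ and }z_n\cap A=\emptyset\text{ for all }n\in I\}.\]
The map $A\mapsto O(A)$ is in $M$, since $I$, $F_0$ and $(y_n\cap F_0)_{n\in I}$ are. Hence so is the family $\mathcal A$ of those $A$ for which $O(A)$ is contained in a member of $\mathcal U$. This family contains $F\setminus M$.

Now $\bigcup_{n\in I}y_n\in G$, so by Corollary~\ref{c:robust} it is disjoint from some $A\in\mathcal A\cap M$. Then $y\in O(A)$. By elementarity, $O(A)$ is contained in a member of $\mathcal U\cap M$. Thus $L(G^\om)\le\kappa$, and so $L(G)\le\kappa$.

For $x\in G$ let $U(x)=\{y\in G:x\notin y\}$. This set is clopen, and it contains $x$ because $x\notin x$. Let $S$ be closed and discrete in $G$. Then $|S|\le L(G)\le\kappa$, so $S$ is a point of $G$ by (G2). This point lies in no $U(x)$ with $x\in S$. Hence $S$ is not a kernel of $U$.
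\end{proof}

\section{Hereditarily Lindel\"of but Not Dually Discrete}\label{sec:dd}

The neighbornet just used does have discrete kernels. One is $\{\{x\}:x\in G\}$, which is too large to be contained in any point of $G$. In the example of this section all discrete sets are countable, and we defeat them one at a time.

\begin{thr}\label{th:main}
Assume \textup{(CH)}. There is a zero-dimensional, submetrizable space $X$ of size $\om_1$ such that:

\textup{(1)} $X^\om$ is hereditarily separable and hereditarily Lindel\"of; and

\textup{(2)} there is a neighbornet on $X$ all of whose kernels are tall.

\noindent In particular, $X$ is not dually discrete, and it is not even a finite union of dually discrete subspaces.
\end{thr}

\subsection{The Construction}

Fix an injection $r:\om_1\to2^\om$. We will define a matrix $h:\om_1\times\om_1\to2$ with zeros on the diagonal. Its \emph{row} $\alpha$ is $h(\alpha,\cdot)$, and its \emph{column} $\beta$ is $h(\cdot,\beta)$.

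For $\gamma\le\om_1$, let $X_\gamma$ be the set $\gamma$ with the coarsest topology that makes $r$ and all the columns $\beta<\gamma$ continuous on $\gamma$. This space is zero-dimensional and submetrizable, and it depends only on $r\rest\gamma$ and $h\rest\gamma^2$. A \emph{basic} subset of $X_\gamma^n$ is obtained by prescribing, for a tuple $t$, finitely many of the values $r(t_m)(l)$ and $h(t_m,\beta)$, where $m<n$, $l<\om$ and $\beta<\gamma$.

Our space is $X=X_{\om_1}$, and our neighbornet is
\[U(\beta)=\{\alpha<\om_1:h(\alpha,\beta)=0\}.\]
Note that the topology which $\gamma$ inherits from $X$ refines that of $X_\gamma$.

For $k\ge1$, a \emph{$k$-family} is a set of injective $k$-tuples of countable ordinals whose ranges are pairwise disjoint. A function $g:T\to2$ \emph{splits} a $k$-family $A\sub T^k$ if, for every $\varepsilon\in2^k$, there are infinitely many $a\in A$ with $g(a_i)=\varepsilon_i$ for all $i<k$.

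Given countably many infinite families of tuples from $T$, each a $k$-family for some $k$, a single $g$ splits them all. To see this, list the pairs $(A,\varepsilon)$ in type $\om$, each infinitely often. At each step pick a member of $A$ which avoids the finitely many ordinals used so far, and define $g$ on its entries according to $\varepsilon$. Then extend $g$ arbitrarily.

By (CH) we can list $H(\om_1)$ as $\{e_\gamma:\gamma<\om_1\}$, with each set appearing uncountably often. At stage $\gamma<\om_1$ we are given $h\rest\gamma^2$, and so $X_\gamma$. If $e_\gamma$ is a finite union of discrete subsets of $X_\gamma$, let $S_\gamma=e_\gamma$. Otherwise let $S_\gamma=\emptyset$. Set $h(\gamma,\gamma)=0$, and do the following, in order.
\begin{enumerate}
\item[(i)] Choose a countable $N_\gamma\prec H(\om_2)$ which has $\gamma$, $e_\gamma$, $S_\gamma$, $r\rest\gamma$ and $h\rest\gamma^2$ as elements, and which includes $N'_\beta$ for all $\beta<\gamma$.
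\item[(ii)] Define row $\gamma$ on $\gamma$. It is $1$ on $S_\gamma$, and on $\gamma\setminus S_\gamma$ it splits every infinite $k$-family $A\in N_\gamma$ with $A\sub(\gamma\setminus S_\gamma)^k$, for every $k$.
\item[(iii)] Choose a countable $N'_\gamma\prec H(\om_2)$ which includes $N_\gamma$ and has the function from (ii) as an element.
\item[(iv)] Define column $\gamma$ on $\gamma$ so that it splits every infinite $k$-family $A\in N'_\gamma$ with $A\sub\gamma^k$, for every $k$.
\end{enumerate}
This completes the construction. Observe that every basic subset of $X_\gamma^k$ belongs to $N_\gamma$. Also, every countable $k$-family $A$ satisfies $A\in N_\gamma$ and $A\sub\gamma^k$ for all large enough $\gamma$.

\subsection{Columns and Rows}

Later columns are generic for every infinite family, and so they do not disturb its derived sets.

\begin{lemma}\label{l:columns}
Let $A\sub\gamma^k$ be a $k$-family with $A\in N'_\gamma$.

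\textup{(1)} Suppose $A$ is infinite, $F\sub\om_1\setminus\gamma$ is finite, and $\varepsilon:k\times F\to2$. Then infinitely many $a\in A$ satisfy $h(a_i,\beta)=\varepsilon(i,\beta)$ for all $i<k$ and $\beta\in F$.

\textup{(2)} Each $A^{(j)}$ is the same whether it is computed in $X_\gamma^k$ or in $X^k$.
\end{lemma}
\begin{proof}
(1) Use induction on $|F|$, the case $F=\emptyset$ being trivial. Let $\beta=\max F$. The set $A'$ of those $a\in A$ which comply with $\varepsilon$ on $F\setminus\{\beta\}$ is infinite. It is definable from $A$, $h\rest\beta^2$ and finitely many ordinals below $\beta$, so $A'\in N'_\beta$. By (iv), column $\beta$ splits $A'$.

(2) The derived set of $A$ in $X_\gamma^k$ is again a $k$-family in $N'_\gamma$, so it is enough to treat $j=1$. A point of $A$ which is isolated in the sense of $X_\gamma^k$ is isolated in the sense of $X^k$.

Conversely, suppose $t\in A$ is not isolated in the sense of $X_\gamma^k$. A basic neighborhood of $t$ in $X^k$ is described, on $\gamma^k$, by a basic neighborhood $O$ of $t$ in $X_\gamma^k$ together with values in finitely many columns $\beta\ge\gamma$. The $k$-family $A\cap O$ is infinite and belongs to $N'_\gamma$. By (1), infinitely many of its members take the prescribed values.
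\end{proof}

A row cannot be generic for every infinite family, because it is constant on $S_\gamma$. But it is generic for the tall ones, and it leaves them tall.

\begin{lemma}\label{l:rows}
Let $A\sub\gamma^k$ be a $k$-family with $A\in N_\gamma$, and suppose $A$ is tall in $X^k$. Let $E\sub\om_1\setminus\gamma$ be finite, and let $\varepsilon:E\times k\to2$. Then
\[\{a\in A:h(\alpha,a_i)=\varepsilon(\alpha,i)\text{ for all }\alpha\in E\text{ and }i<k\}\]
is tall in $X^k$. In particular it is non-empty.
\end{lemma}
\begin{proof}
First let $E=\{\alpha\}$, and call the displayed set $B$. We have $A\in N_\alpha$ and $A\sub\alpha^k$. Work in $X_\alpha^k$, where $A$ is tall by Lemma~\ref{l:columns}(2).

For $i<k$ the map $a\mapsto a_i$ is continuous and one-to-one on $A$. So if $S$ is discrete in $X_\alpha$, then $\{a\in A:a_i\in S\}$ is discrete. Hence the members of $A$ with an entry in $S_\alpha$ form a finite union of discrete sets. By Lemma~\ref{l:tall}(1), the set $A_0=A\cap(\alpha\setminus S_\alpha)^k$ is tall.

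For each $j<\om$ and each basic $O\sub X_\alpha^k$, the $k$-family $O\cap A_0^{(j)}$ belongs to $N_\alpha$. If it is infinite then row $\alpha$ splits it, by (ii), so it has infinite intersection with $B$. By Lemma~\ref{l:tall}(3), $B\cap A_0$ is tall in $X_\alpha^k$, and hence so is $B$. Now $B\in N'_\alpha$ by (iii). So Lemma~\ref{l:columns}(2) shows that $B$ is tall in $X^k$.

Since $B\in N_{\alpha'}$ for every $\alpha'>\alpha$, the general case follows by treating the elements of $E$ in increasing order.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Below, $M$ is a countable elementary submodel containing $r$, $h$ and $(N_\gamma)_{\gamma<\om_1}$, and $\delta=M\cap\om_1$. We use three observations.

(a) Let $P\in M$ be a set of injective $k$-tuples from $\om_1$, one of which has no entry in $M$. Then $P$ includes an uncountable $k$-family which belongs to $M$. Indeed, take a maximal $k$-family inside $P$ which belongs to $M$. If it were countable then all its entries would be in $M$, and it would not be maximal.

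(b) If $A\in M$ is a countable $k$-family, then $A\sub M$. By elementarity there is also a $\gamma<\delta$ with $A\in N_\gamma$ and $A\sub\gamma^k$.

(c) Every neighborhood of a point $t\in X^n$ includes one of the form
\[O(t,F)=\{s\in O:h(s_m,\beta)=h(t_m,\beta)\text{ for all }m<n\text{ and }\beta\in F\},\]
where $O\in M$ is a basic neighborhood of $t$, and $F\sub\om_1\setminus\delta$ is finite.

\medskip
\noindent\textbf{Claim 1.} \emph{Each $X^n$ is hereditarily separable.}

Let $Y\sub X^n$, and take $M$ with $Y\in M$. Given $t\in Y\setminus M$ and a neighborhood $O(t,F)$ as in (c), we find a point of $Y\cap M$ in that neighborhood.

Let $a=(a_0,\d\-ots,a_{k-1})$ list, without repetition, the entries of $t$ which are not in $M$. For a $k$-tuple $b$, write $t[b]$ for the result of replacing each occurrence of $a_i$ in $t$ by $b_i$. The map $b\mapsto t[b]$ is in $M$. So is the set $P$ of injective $k$-tuples $b$ with $t[b]\in Y\cap O$, and $a\in P$.

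By (a), $P$ includes a countably infinite $k$-family $A\in M$. By (b) and Lemma~\ref{l:columns}(1), some $b\in A$ has $h(b_i,\beta)=h(a_i,\beta)$ for all $i<k$ and $\beta\in F$. Then $t[b]\in Y\cap M\cap O(t,F)$.

\medskip
\noindent\textbf{Claim 2.} \emph{Each $X^n$ is hereditarily Lindel\"of.}

Let $\mathcal U$ be a family of open subsets of $X^n$, and take $M$ with $\mathcal U\in M$. We show that every $t\in\bigcup\mathcal U$ lies in a member of $\mathcal U\cap M$. By elementarity, it suffices to find a set in $M$ which contains $t$ and is included in a member of $\mathcal U$.

Choose $O(t,F)$ inside a member of $\mathcal U$. If $F=\emptyset$ then $O$ is such a set. Otherwise let $a=(a_0,\ldots,a_{k-1})$ list $F$, and put $\varepsilon(m,i)=h(t_m,a_i)$. For a $k$-tuple $b$ let
\[V(b)=\{s\in O:h(s_m,b_i)=\varepsilon(m,i)\text{ for all }m<n\text{ and }i<k\}.\]
Let $P$ consist of the injective $k$-tuples $b$ such that $V(b)$ is included in a member of $\mathcal U$, and $h(t_m,b_i)=\varepsilon(m,i)$ whenever $t_m<\delta$ and $i<k$. All the parameters here are in $M$. So $P\in M$, and $a\in P$.

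By (a), $P$ includes an uncountable $k$-family in $M$. By Claim~1 and Lemma~\ref{l:tall}(2), that family has a countable subfamily $A$ which is tall in $X^k$, and we can take $A\in M$.

Let $E=\{t_m:t_m\ge\delta\}$. Note that $\varepsilon(m,i)$ depends only on $t_m$ and $i$. So by (b) and Lemma~\ref{l:rows}, some $b\in A$ has $h(t_m,b_i)=\varepsilon(m,i)$ whenever $t_m\in E$ and $i<k$. The same equations hold for $t_m<\delta$, because $b\in P$. Hence $t\in V(b)$, and $V(b)\in M$ is the required set.

\medskip
Both properties pass from the finite powers to $X^\om$, since each basic open subset of $X^\om$ depends on finitely many coordinates. This proves (1).

\medskip
\noindent\textbf{Claim 3.} \emph{Every kernel of $U$ is tall.}

Suppose $S\sub X$ is not tall. By Lemma~\ref{l:tall}(1), $S=S^1\cup\cdots\cup S^l$ with each $S^i$ discrete in $X$. By Claim~2, $S$ is countable. Each point of $S^i$ is isolated in $S^i$ by a basic set, which mentions only finitely many columns. So for all large enough $\gamma$, we have $S\sub\gamma$ and every $S^i$ is discrete in $X_\gamma$.

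Choose such a $\gamma$ with $e_\gamma=S$. Then $S_\gamma=S$, so by (ii) $h(\gamma,\beta)=1$ for all $\beta\in S$. In other words, $\gamma\notin U(S)$. This proves (2).

\medskip
Finally, suppose $X$ were a finite union of dually discrete subspaces. Restrict $U$ to each of them and take discrete kernels. Their union would be a kernel of $U$ which is not tall. \hfill$\square$

\medskip
The example can be given as much algebraic structure as one likes. We use two standard facts, both of which can be found in \cite{Arh}. The first is the duality of Zenor \cite{Zen} and Velichko: if $Y^\om$ is hereditarily Lindel\"of then $C_p(Y)^\om$ is hereditarily separable, and if $Y^\om$ is hereditarily separable then $C_p(Y)^\om$ is hereditarily Lindel\"of. The second is that $Y$ embeds as a closed subspace in $C_p(C_p(Y))$. Applying the first fact twice, and then the second, we see that $Z=C_p(X)$ witnesses the following.

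\begin{cor}
Assume \textup{(CH)}. There is a space $Z$ such that $C_p(Z)^\om$ is hereditarily Lindel\"of and hereditarily separable, but $C_p(Z)$ is not dually discrete.
\end{cor}

Some assumption is needed for an example of size $\om_1$. Lindel\"of spaces of size less than $\mathfrak d$ are Menger, and hence $D$ \cite{Aur}. So the existence of a Lindel\"of space of size $\om_1$ which is not dually discrete is independent of ZFC. Larger spaces are another matter.

\begin{ques}
Is there, in ZFC, a Lindel\"of space which is not dually discrete? Is there one if $\mathfrak d=\om_1$?
\end{ques}

\section{Function Spaces and Groups}\label{sec:cp}

In this section $\kappa=\om$ and $G=G_\om$, so we are working in ZFC, and `small' means finite. The next result is simply Theorem~\ref{th:machine} in this case.

\begin{thr}
There is a zero-dimensional Boolean topological group which is not $D$, but whose countable power is Lindel\"of.
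\end{thr}

As $G$ is an ideal of subsets of itself, it can also be used to define a topology. This turns it into a space of continuous functions.

\begin{thr}\label{th:cp}
There is a Lindel\"of space $Z$, with exactly one non-isolated point, such that $C_p(Z)^\om$ is Lindel\"of but $C_p(Z)$ is not $D$.
\end{thr}
\begin{proof}
Let $Z=G\cup\{\infty\}$, where $\infty$ is a new point. The points of $G$ are isolated, and the neighborhoods of $\infty$ are the sets $Z\setminus y$, for $y\in G$. By (G1) and (G2), $G$ is an ideal containing all its own finite subsets, so $Z$ is Hausdorff and zero-dimensional. As $G\notin G$, the point $\infty$ is not isolated. Every $y\in G$ is countable, so $Z$ is Lindel\"of.

The $\{0,1\}$-valued members of $C_p(Z)$ which vanish at $\infty$ form a closed subspace. They are exactly the characteristic functions of the members of $G$, and this subspace is homeomorphic to $G$. By Theorem~\ref{th:machine}, $C_p(Z)$ is not $D$.

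Let $\mathcal U$ be an open cover of $C_p(Z)^\om$, and let $M$ be suitable with $Z,\infty,\mathcal U\in M$. We show that $\mathcal U\cap M$ covers. Take $f=(f_n)_n$ in $C_p(Z)^\om$. Let $f'_n$ agree with $f_n$ on $Z\cap M$, and have the value $f_n(\infty)$ elsewhere. Each $f'_n$ is continuous, so $(f'_n)_n$ lies in a member of $\mathcal U$.

Hence there are a finite $I\sub\om$, a finite $F_0\sub Z\cap M$ containing $\infty$, a finite $F_1\sub G\setminus M$, and rational open intervals $J_{n,x}\ni f_n(x)$, for $n\in I$ and $x\in F_0$, with the following property. For finite $A\sub G$, let $O(A)$ be the set of all $g\in C_p(Z)^\om$ such that, for every $n\in I$,
\[g_n(x)\in J_{n,x}\text{ for }x\in F_0,\qquad\text{and}\qquad g_n(x)\in J_{n,\infty}\text{ for }x\in A.\]
Then $O(F_1)$ is contained in a member of $\mathcal U$.

The map $A\mapsto O(A)$ is in $M$. Hence so is the family $\mathcal A$ of those $A$ for which $O(A)$ is contained in a member of $\mathcal U$, and $F_1\in\mathcal A$. By continuity of the $f_n$ at $\infty$, the set
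\[y=\{x\in G:f_n(x)\notin J_{n,\infty}\text{ for some }n\in I\}\]
belongs to $G$. By Corollary~\ref{c:robust}, $y$ is disjoint from some $A\in\mathcal A\cap M$. Then $f\in O(A)$, and by elementarity $O(A)$ is contained in a member of $\mathcal U\cap M$.
\end{proof}

\section{Box and Nabla Products}\label{sec:box}

Now we run the machine at an uncountable $\kappa$ with $\kappa^{<\kappa}=\kappa$. One can take $\kappa=\om_1$ under (CH), $\kappa=\mathfrak c$ under Martin's Axiom, and $\kappa=\mu^+$ whenever $\mu$ is infinite and $2^\mu=\mu^+$. So if there is no such $\kappa$ then the Singular Cardinals Hypothesis fails, and that requires large cardinals.

\begin{thr}\label{th:box}
Suppose $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$, and let $G=G_\kappa$. Then $\square G^\om$ and $\nabla G^\om$ are paracompact, but neither is $D$.
\end{thr}
\begin{proof}
Let $q:\square G^\om\to\nabla G^\om$ be the quotient map. It is open. Small intersections of open sets are open in $G$, hence in $\square G^\om$, and hence in the quotient $\nabla G^\om$. By Theorem~\ref{th:machine}, $\square G^\om$ has Lindel\"of number at most $\kappa$, and so does its continuous image $\nabla G^\om$.

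Boxes $V=\prod_nV_n$ with clopen sides form a clopen base for $\square G^\om$. For such a box, $q^{-1}(q(V))$ is a countable union of clopen boxes, and so is clopen. Thus the sets $q(V)$ form a clopen base for $\nabla G^\om$. They separate points, since two sequences with different images under $q$ differ infinitely often.

Therefore, in either space, every open cover is refined by a clopen cover $\{W_\xi:\xi<\kappa\}$. The sets $W_\xi\setminus\bigcup_{\eta<\xi}W_\eta$ are open and pairwise disjoint, and they cover. So both spaces are paracompact.

To see that they are not $D$, we embed $G$ in each as a closed subspace. Countable intersections of open sets are open in $G$. So the map $c$, which sends a point to the corresponding constant sequence, embeds $G$ in $\square G^\om$, and its image is closed.

For the nabla power use $q\circ c$, as in \cite[Section~2.3]{BG}. This map is continuous and one-to-one. It is an embedding, because it carries an open set $W\sub G$ onto $q(W^\om)\cap q(c(G))$. Suppose $f\in\square G^\om$ is not eventually constant. Choose infinitely many pairwise disjoint pairs $\{n,n+1\}$ with $f(n)\ne f(n+1)$. Take an open box $V$ around $f$ such that $V_n\cap V_{n+1}=\emptyset$ for each chosen pair. Then $q(V)$ is a neighborhood of $q(f)$ which misses $q(c(G))$. So $q(c(G))$ is closed.
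\end{proof}

The factor $G$ is far from compact, and most of the positive theory of box products concerns compact factors. For these, the question behind \cite{BG} remains.

\begin{ques}
If $K$ is compact and $\square K^\om$ is paracompact, must $\square K^\om$ be $D$? Must it at least be dually discrete?
\end{ques}

\end{document}
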